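\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cc}{\mathsf c}
\newcommand{\DD}{\mathcal D}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\title{Entire Solutions of Gradient-Weighted Hessian Equations\\
up to the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine all nonnegative admissible entire solutions of the
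$p$-$k$-Hessian equation $\sigma_k(-D(|Du|^{p-2}Du))=u^\alpha$ for
$p>1$, $kp<n$, and every positive $\alpha$ up to the Sobolev exponent.
Below that exponent the only solution is zero. At that exponent the
nonzero solutions form one explicit radial family. No energy, decay, or
boundedness hypothesis is made, and the Euclidean norm may be replaced
by any smooth uniformly convex norm. Newton's inequalities show that
the curvature condition imposed by the equation on a level set
persists along its inner normal lines. Together with a doubling of
variables, this gives a sharp gradient bound for viscosity solutions.
In the critical case we localize the bound to a ball selected by a
second rescaling.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Sobolev exponent separates nonexistence from existence for entire
solutions of the Lane--Emden equation
\[
 -\Delta u=u^\alpha,\qquad u>0\quad\text{in }\RR^n .
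\]
Gidas and Spruck~\cite{GS} proved that there is no solution for
$1<\alpha<\frac{n+2}{n-2}$. Caffarelli, Gidas, and Spruck~\cite{CGS}
found all solutions for $\alpha=\frac{n+2}{n-2}$. Neither theorem
restricts the behavior of $u$ at infinity.

For the $p$-Laplacian, the subcritical theorem is due to Serrin and
Zou~\cite{SZ}. Critical solutions of finite energy were classified in
\cite{DMMS,Ve16,Sc}, and by Ciraolo, Figalli, and
Roncoroni~\cite{CFR} for general norms. Catino, Monticelli, and
Roncoroni~\cite{CMR}, Ou~\cite{Ou}, and V\'etois~\cite{Ve24} removed
the energy hypothesis under restrictions on $n$ and $p$ or on the
growth of the solution.

For the $k$-Hessian operator, Tso~\cite{Tso} identified the critical
exponent, and Phuc and Verbitsky~\cite{PV} settled the corresponding
differential inequality. Dai, Fu, Gui, and Qin~\cite{DFGQ} recently
proved the optimal Liouville theorem and classified the critical
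solutions. Analogous results for the $p$-Monge--Amp\`ere operator were
obtained in \cite{pMA} by a maximum principle for an auxiliary function
of $u$ and $|Du|$.

Trudinger and Wang~\cite{TW} introduced the $p$-$k$-Hessian operators
$\sigma_k(D(|Du|^{p-2}Du))$, which contain both the $p$-Laplacian and
the $k$-Hessian. With a different parametrization, these are the
gradient-weighted Hessian operators whose exterior potentials Wang and
Yang~\cite{WY} used to prove Minkowski inequalities. Integral estimates
give nonexistence results for the associated differential inequalities;
see \cite{pH} and its references. A result for the inequality cannot
go beyond the exponent $nk(p-1)/(n-kp)$, above which there are radial
supersolutions. In this paper we treat the equation
\begin{equation}\label{eq:main}
 \sigma_k\bigl(-D(|Du|^{p-2}Du)\bigr)=u^\alpha
\end{equation}
in the whole remaining range, up to and including the Sobolev exponent.

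Fix
\[
 k\ge1,\quad p>1,\quad kp<n,\qquad
 m=k(p-1),\quad q=\frac p{p-1},\quad
 \alpha_*=\frac{nm+kp}{n-kp}.
\]
We allow $|\cdot|$ to be any norm whose square is smooth, with positive
definite Hessian, away from the origin. Let $|\cdot|_*$ be the dual
norm. For $\xi\ne0$ and a symmetric matrix $A$, put
\[
 \mathcal A(\xi)=\tfrac1pD^2|\xi|_*^p,\qquad
 W(\xi,A)=\mathcal A(\xi)^{1/2}A\,\mathcal A(\xi)^{1/2},\qquad
 W[u]=W(Du,-D^2u).
\]
Equation \eqref{eq:main} is understood as $\sigma_k(W[u])=u^\alpha$.
For the Euclidean norm this is its literal meaning. We write $\Gamma_k$
for the G\aa rding cone $\{\sigma_1>0,\dots,\sigma_k>0\}$.

\medskip\noindent\textbf{The notion of solution in Theorems A and B.}
A solution is a continuous function $u\ge0$ with the following
properties, in which $\phi$ is a $C^2$ function with $D\phi(x)\ne0$.
\begin{enumerate}[label=\textup{(S\arabic*)},itemsep=2pt]
\item If $u-\phi$ has a local minimum at $x$, then
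$W[\phi](x)\in\Gb_k$ and $\sigma_k(W[\phi](x))\ge u(x)^\alpha$.
\item If $u-\phi$ has a local maximum at $x$ and
$W[\phi](x)\in\Gamma_k$, then $\sigma_k(W[\phi](x))\le u(x)^\alpha$.
\item There is no ball on which $u$ is a positive constant.
\end{enumerate}
Critical points are treated here as in Birindelli and
Demengel~\cite{BD}. Classical admissible solutions satisfy
(S1)--(S3). For $k=1$, so do locally bounded nonnegative weak
solutions, since they are $C^1$, and are $C^2$ where $Du\ne0$.

\begin{thmA}
If $0<\alpha<\alpha_*$, the only solution of \eqref{eq:main} in
$\RR^n$ is $u\equiv0$. If $m<\alpha<\alpha_*$, every solution in a
domain $\Omega\ne\RR^n$ satisfies
\begin{equation}\label{eq:universal}
 u(x)\le C\dist(x,\partial\Omega)^{-\frac{kp}{\alpha-m}},
\end{equation}
where $C$ depends only on $n,k,p,\alpha$ and the norm.
\end{thmA}

At $\alpha=\alpha_*$ there are explicit solutions, so the exponent in
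Theorem~A is optimal. The second theorem says that there are no others.

\begin{thmB}
Let $\alpha=\alpha_*$, and let $u\not\equiv0$ be a solution of
\eqref{eq:main} in $\RR^n$. Then, for some $\Lambda>0$ and
$x_0\in\RR^n$,
\[
 u(x)=\left[\binom nk\Bigl(\frac{n-kp}{m}\Bigr)^{m}\right]^{\frac1{\alpha_*-m}}
 \Lambda^{\frac{n-kp}{m+1}}
 \bigl(1+\Lambda^q|x-x_0|^q\bigr)^{-\frac{n-kp}{kp}} .
\]
\end{thmB}

To our knowledge both theorems are new whenever $k\ge2$ and $p\ne2$,
already for the Euclidean norm. For $k=1$, Theorem~B covers every
$1<p<n$ and every norm as above, without the energy, growth, or
dimension restrictions of the papers just cited. The proofs do not use
the known cases.

The main step compares $|Du|_*$ with the slope of a radial solution at
the same height. The radial solution is taken in the real dimension
$N\ge n$ for which $\alpha$ is critical. Comparisons with
one-dimensional models go back to Kr\"oger~\cite{Kr} and Bakry and
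Qian~\cite{BQ}, and their two-point form to Andrews and
Clutterbuck~\cite{AC} and Andrews and Xiong~\cite{AX}. As in \cite{WY},
we express the operator through the curvatures of the level sets and
control these by Newton's inequalities. The new ingredient is
Lemma~\ref{lem:invariance}, which transports the resulting curvature
condition from one point to the other.

As in \cite{pMA}, the sharp gradient bound yields rigidity when $u$
attains its maximum. To remove that hypothesis in the critical case,
we rescale at the first radius where $u$ departs from a radial
solution, in the manner of Schoen's analysis of isolated blow-up
points; see \cite{Li}. The gradient bound on a ball then takes the
place of the Pohozaev identity.

Section~\ref{sec:notation} collects the algebraic conventions.
Section~\ref{sec:prep} contains the comparison principles, the
continuity estimate, and the construction of the radial profiles.
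Section~\ref{sec:gradient} proves the gradient bound and Theorem~A, and
Section~\ref{sec:critical} proves Theorem~B.

Appendix~\ref{app:ell} supplies the regularity near the fundamental
solution that is used in Section~\ref{sec:critical}.

\section{Notation and algebraic conventions}\label{sec:notation}

Balls, distances, and Lipschitz constants refer to $|\cdot|$. The
Euclidean norm is $\|\cdot\|$. Our assumptions give $n\ge2$ and
$k\le n-1$. For a symmetric matrix, or its eigenvalue vector, set
\[
 F(B)=\sigma_k(B)\ \text{ if }B\in\Gamma_k,\qquad
 F(B)=0\ \text{ otherwise}.
\]
The function $F$ is continuous and nondecreasing. The cones $\Gamma_k$
and $\Gb_k$ are stable under addition of nonnegative matrices, and
$\Gamma_k=\Gb_k\cap\{\sigma_k>0\}$. The Newton tensor
$T_{k-1}=\partial\sigma_k/\partial B$ is positive definite on
$\Gamma_k$. Deleting one entry from a vector in $\Gamma_k$ leaves a
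vector in $\Gamma_{k-1}$.

Let $|e|=1$. Linear coordinates are \emph{adapted to $e$} if they are
orthonormal for the Hessian of $\frac12|\cdot|^2$ at $e$, and $e$ is the
last basis vector $e_n$. In such coordinates both $|\cdot|$ and
$|\cdot|_*$ agree with the Euclidean norm to second order at $e_n$.
Hence
\[
 D|\cdot|(re)=e_n,\qquad D^2|\cdot|(re)=r^{-1}I\oplus0,\qquad
 \mathcal A(e_n)=I\oplus(p-1).
\]
The eigenvalues of $W(\xi,A)$ are those of $\mathcal A(\xi)A$ and do
not depend on the linear coordinates.

Suppose that $V'<0$, and put $\chi=|V'|^{p-1}$. If $D\rho=e_n$ and
$D^2\rho=K\oplus0$ at a point, where $K$ has eigenvalues
$\kappa\in\RR^{n-1}$, then
\begin{equation}\label{eq:eigen}
 W[V\circ\rho]\quad\text{has eigenvalues}\quad(\chi\kappa,\chi').
\end{equation}
In particular, with $r=|x|$,
\begin{equation}\label{eq:radial}
 \sigma_k\bigl(W[V(|x|)]\bigr)
 =\frac1k\binom{n-1}{k-1}r^{1-n}\bigl(r^{n-k}|V'|^m\bigr)',
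\end{equation}
and $W[V(|x|)]\in\Gamma_k$ exactly when this quantity is positive. For
$V=-Ar^q$ it equals $\binom nk(qA)^m$.

Except in the last paragraph of the proof of Theorem~A, we assume
$m<\alpha\le\alpha_*$. Define
\[
 N=\frac{kp(\alpha+1)}{\alpha-m},\qquad
 \beta=\frac{N-kp}{m},\qquad \gamma=\frac\beta q,\qquad
 \nu=\frac{\alpha-m}{kp}.
\]
Then $N\ge n$, with equality exactly when $\alpha=\alpha_*$, and
\begin{equation}\label{eq:exponents}
 \alpha\beta=N+q,\qquad \nu\beta=1+\frac1m,\qquad
 \frac{\alpha+1}{N}=\frac{m+1}{m\beta}.
\end{equation}
After multiplying $u$ by a constant, we work with the equation
\begin{equation}\label{eq:normalized}
 \sigma_k(W[u])=\cc\,u^\alpha,\qquad \cc=\binom Nk\beta^m .
\end{equation}
From now on a solution means a solution of \eqref{eq:normalized}. The
map $u\mapsto Mu(M^\nu\,\cdot\,)$ preserves solutions.

For $\lambda\in\RR^{n-1}$ and $1\le j\le n-1$,
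\begin{equation}\label{eq:newton}
 (j+1)\sigma_{j+1}(\lambda)\sigma_{j-1}(\lambda)
 \le\frac{j(N-1-j)}{N-j}\,\sigma_j(\lambda)^2 .
\end{equation}
For $N=n$ this is Newton's inequality, and the coefficient increases
with $N$. Put $H_j=\sigma_j(\lambda)/\binom{N-1}{j}$ for $0\le j\le k$.
If $k\ge2$ and $\lambda\in\Gamma_{k-1}$, then \eqref{eq:newton} shows
that $H_j/H_{j-1}$ is nonincreasing for $1\le j\le k$. Therefore
\begin{equation}\label{eq:maclaurin}
 H_1\ge H_{k-1}^{1/(k-1)}\ge H_k/H_{k-1}.
\end{equation}

\begin{lemma}\label{lem:schur}
Let $B\in\Gb_k$ be an $n\times n$ matrix with $B_{nn}<0$, and let $B'$
be the Schur complement of $B_{nn}$. Then $B'\in\Gamma_k$ and
$\sigma_k(B')\ge c_0|B_{nn}|^k$, where $c_0=c_0(n,k)>0$.
\end{lemma}
\begin{proof}
By approximation we may assume $B\in\Gamma_k$. Write
$B=(B'\oplus0)-|B_{nn}|\,v\otimes v$ with $v_n=1$. Then
$B'\oplus0\in\Gamma_k$. Its Newton tensor is positive definite and block
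diagonal, with last entry $\sigma_{k-1}(B')$. Since $\sigma_k$ is affine
in rank-one directions,
\[
 0<\sigma_k(B)=\sigma_k(B')-|B_{nn}|\,T_{k-1}(B'\oplus0)(v,v)
 \le\sigma_k(B')-|B_{nn}|\,\sigma_{k-1}(B').
\]
Maclaurin's inequality $\sigma_{k-1}\ge c\,\sigma_k^{(k-1)/k}$ completes
the proof.
\end{proof}

\section{Viscosity solutions and radial profiles}\label{sec:prep}

Let $f\ge0$ be continuous. We call $u$ a \emph{supersolution}, or a
\emph{subsolution}, \emph{with right side $f$} if (S1), or (S2), holds
with $f(x)$ in place of $u(x)^\alpha$. Both properties pass to locally
uniform limits. They also extend by continuity to the closed semijets
$\overline J^{2,\pm}$ with nonzero gradient.

\subsection{Comparison with smooth functions}

\begin{lemma}\label{lem:comparison}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $u\ge0$ be a supersolution in $\RR^n$ with right side $0$. If
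$u\ge t>0$ on $\partial B_R$, then $u\ge t(R/|x|)^{(n-kp)/m}$ for
$|x|\ge R$.
\item Let $u$ be a solution near $\overline B_R$. Let
$V\in C^1([0,\infty))\cap C^2((0,\infty))$ satisfy $V'(0)=0$ and $V'<0$
on $(0,\infty)$. Suppose that $F(W[V(|x|)])\le f(x)$ for $x\ne0$, where
$f$ is continuous on $\RR^n$ and $f<\cc u^\alpha$ on $\overline B_R$.
Then the minimum of $u-V(|x|)$ over $\overline B_R$ is attained on
$\partial B_R$.
\item Let $\Phi$ be smooth on a connected open set, with $D\Phi\ne0$,
$W[\Phi]\in\Gb_k$, and $T_{k-1}(W[\Phi])>0$. If $u\ge\Phi$ is a
supersolution with right side $\sigma_k(W[\Phi])$, then either $u>\Phi$
everywhere or $u\equiv\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $\beta'>(n-kp)/m$, the function $\phi=t(R/|x|)^{\beta'}$ has
$\sigma_k(W[\phi])<0$ by \eqref{eq:radial}. A negative infimum of
$u-\phi$ on $\{|x|\ge R\}$ would be attained at an interior point,
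contrary to (S1). Now let $\beta'$ decrease to $(n-kp)/m$.

(ii) Otherwise, for all $z$ near $0$, the function $u-V(|\cdot-z|)$
attains its minimum only in the interior. By (S1) the minimum point
must be $z$. Thus $u(z')-u(z)\ge V(|z'-z|)-V(0)$ for all $z,z'$ near
$0$. Exchanging $z$ and $z'$ gives $Du=0$ near $0$. Since
$\cc u^\alpha>f\ge0$, this contradicts (S3).

(iii) If both alternatives fail, there is a Euclidean ball
$\{\|x-z\|<\varrho\}$ in $\{u>\Phi\}$ whose closure lies in the domain
and meets $\{u=\Phi\}$ at exactly one point $x_1$. Put
$\zeta=e^{-\Lambda\|x-z\|^2}-e^{-\Lambda\varrho^2}$. Then
\[
 \sigma_k(W[\Phi+\eps\zeta])
 =\sigma_k(W[\Phi])-\eps\mathcal L\zeta+O(\eps^2),
\]
where $\mathcal L$ is linear and locally uniformly elliptic. For large
$\Lambda$ we have $\mathcal L\zeta>0$ on a small closed ball about
$x_1$. For small $\eps>0$, the function $u-\Phi-\eps\zeta$ is positive
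on the boundary of that ball and vanishes at $x_1$. At its minimum the
supersolution inequality fails.
\end{proof}

Part (ii) shows that locally uniform limits of solutions satisfy (S3),
and so are solutions. Indeed, if $u_j$ tends to a positive constant on a
ball, then (ii) fails for $u_j$ and $V=-Ar^q$ when $A>0$ is small and
$j$ is large.

\subsection{Doubling of variables}

We use the theorem on sums \cite[Theorem~3.2]{CIL} in the following
form. Let $\rho$ be continuous, let $\omega$ be smooth on $(0,\infty)$,
and suppose that
\[
 \rho(y)-\rho(x)-\omega(|y-x|)-\eps\|x-z\|^2
\]
has a local maximum at $(x,y)$ with $x\ne y$. Let $\xi$ and $A^0$ be the
gradient and the Hessian of $\omega(|\cdot|)$ at $y-x$. Then there are
symmetric matrices $X,Y,A$, with $A$ as close to $A^0$ as we wish, such
that
\begin{gather}
 (\xi,Y)\in\overline J^{2,+}\rho(y),\qquad
 \bigl(\xi-2\eps(x-z),\,X-2\eps I\bigr)\in\overline J^{2,-}\rho(x),
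 \label{eq:jets}\\
 Y(\eta,\eta)-X(\zeta,\zeta)\le A(\eta-\zeta,\eta-\zeta)
 \qquad(\eta,\zeta\in\RR^n).\label{eq:sums}
\end{gather}

\begin{lemma}\label{lem:matrices}
Let $X_j,Y_j,A_j$ satisfy \eqref{eq:sums}. Suppose that $Y_j\to Y$ and
$A_j\to d^{-1}I\oplus(-\vartheta)$, where $d>0$ and $\vartheta\ge0$.
Then $Y_{nn}\le-\vartheta$, and
\[
 K(\eta',\eta')=\max_{t\in\RR}Y\bigl((\eta',t),(\eta',t)\bigr)
\]
is a quadratic form on $\RR^{n-1}$ with $K\le d^{-1}I$ and
$Y\le K\oplus0$. For each $0\le s<d$,
\[
 X_j\ge\bigl(K(I-sK)^{-1}\oplus0\bigr)-o(1)I .
\]
\end{lemma}
\begin{proof}
Taking $\zeta=0$ gives $Y\le d^{-1}I\oplus(-\vartheta)$. If $Y_{nn}<0$,
then $K$ is the Schur complement of $Y_{nn}$. If $Y_{nn}=0$, the same
inequality forces the last row of $Y$ to vanish. In both cases the
maximum is attained at a linear function $t(\eta')$.

Diagonalize $K$, with eigenvalues $\kappa_i\le1/d$. Given $\zeta$,
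choose $\eta_i=\zeta_i/(1-s\kappa_i)$ for $i<n$, and $\eta_n=t(\eta')$.
Then \eqref{eq:sums} gives
\[
 X_j(\zeta,\zeta)+o(1)\|\zeta\|^2
 \ge\sum_{i<n}\frac{\kappa_i-s^2\kappa_i^2/d}{(1-s\kappa_i)^2}\,\zeta_i^2
 \ge\sum_{i<n}\frac{\kappa_i}{1-s\kappa_i}\,\zeta_i^2 .\qedhere
\]
\end{proof}

The next estimate follows the method of Ishii and Lions~\cite{IL}, with
Lemma~\ref{lem:schur} replacing uniform ellipticity.

\begin{proposition}[Continuity estimate]\label{prop:continuity}
Let $0\le u\le2$ be a supersolution with right side $0$ and a
subsolution with constant right side $C_0$ in $\Omega$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On compact subsets of $\Omega$, the $C^{1/2}$ norm of $u$ is
bounded independently of $u$.
\item If $\Omega=\RR^n$, then $u$ is Lipschitz.
\item If $\Omega$ is a ball and $u$ is Lipschitz in a neighborhood of
$\partial\Omega$ in $\overline\Omega$, then $u$ is Lipschitz on
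$\overline\Omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\omega(d)=\tau\sqrt d+Ld/(1+d)$, with $L\ge4$ and $0<\tau\le1$. On
$(0,1]$ we have $\omega'\ge L/4$ and $-\omega''\ge\omega'/2$. For fixed
$L$ and $\tau$, the ratio $-d\omega''/\omega'$ lies between two positive
constants on this interval.

We claim that for $L\ge L_0(n,k,p,C_0)$ there is $\eps_0>0$, depending
on $L$ and $\tau$ but not on $u$, such that
\begin{equation}\label{eq:IL}
 u(x)-u(y)-\omega(|y-x|)-\eps\|x-z\|^2
\end{equation}
has no positive local maximum in $\Omega\times\Omega$ when
$0\le\eps\le\eps_0$.

Suppose instead that such maxima $(x_j,y_j)$ exist for functions $u_j$,
points $z_j$, and $\eps_j\to0$. Positivity gives
$0<d_j:=|y_j-x_j|<1$ and $\eps_j\|x_j-z_j\|\to0$. Along a subsequence,
$(y_j-x_j)/d_j\to e$ and
$-d_j\omega''(d_j)/\omega'(d_j)\to\vartheta>0$. Use coordinates adapted
to $e$, and apply \eqref{eq:jets}--\eqref{eq:sums} to $\rho=-u_j$.
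Divide the gradients by $\omega'(d_j)$ and the matrices by
$\omega'(d_j)/d_j$. Both gradients then tend to $e_n$, and we may
arrange that $A_j\to I\oplus(-\vartheta)$.

The matrices $Y_j$ are bounded above, and (S1) gives
$W(\xi_j,Y_j)\in\Gb_k\subset\Gb_1$. Hence they are bounded, and we may
assume $Y_j\to Y$. The matrix $W(e_n,Y)\in\Gb_k$ has last entry at most
$-(p-1)\vartheta$, and its Schur complement is the form $K$ of
Lemma~\ref{lem:matrices}. That lemma with $s=0$, Lemma~\ref{lem:schur},
and (S2) at $x_j$ give
\[
 c_0(p-1)^k\vartheta^k\le F(K\oplus0)
 \le\limsup_j C_0\,d_j^{\,k}\,\omega'(d_j)^{-m}
 \le C_0(2\vartheta)^k(L/4)^{-m}.
\]
This is false for large $L$, which proves the claim.

Take $L=L_0$ and $\eps=\eps_0$. If $\Omega\supset B_R(z)$ with $R$ large
in terms of $\tau$, a positive supremum of \eqref{eq:IL} would be
attained. Hence $u(z)-u(y)\le\omega(|y-z|)$ on $B_R(z)$. With $\tau=1$
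and a dilation, this proves (i). Letting $\tau\to0$ proves (ii). For
(iii), take $\eps=0$, and choose $L$ so large that \eqref{eq:IL} is
nonpositive for every $\tau$ whenever $x$ or $y$ lies on
$\partial\Omega$. Then let $\tau\to0$.
\end{proof}

\subsection{Radial profiles}

Set
\[
 U(r)=(1+r^q)^{-\gamma},\qquad U_M(r)=MU(M^\nu r).
\]
Then $|U_M'|=\varphi_M(U_M)$, where
\begin{equation}\label{eq:slope}
 \varphi_M(t)=\beta M^{\frac1{m\beta}}\,t^{1+\frac1\beta}
 \bigl(1-(t/M)^{1/\gamma}\bigr)^{1/p},\qquad 0\le t\le M.
\end{equation}
For fixed $t>0$ this is strictly increasing in $M$.

For $0<\theta\le1$ and a decreasing function $V(r)$, with
$\chi=|V'|^{p-1}$, consider the equation
\begin{equation}\label{eq:ode}
 k\theta r\,\frac{\chi'}{\chi}=b-N+k,\qquad
 b:=N\beta^m\,\frac{(\theta r)^kV^\alpha}{\chi^k}.
\end{equation}
For $\theta=1$ this is the radial form of \eqref{eq:normalized} in
dimension $N$. It is solved by every $U_M$, and $b=N/(1+r^q)$ for $U$.

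\begin{definition}[Profile]
Let $0<\theta<1$. A \emph{$\theta$-profile} is a solution
$V\in C^2([r_0,r_1])$ of \eqref{eq:ode}, with $r_0>0$, $V'<0$,
$V(r_0)>1$, and $V(r_1)=0$, such that
\begin{equation}\label{eq:bcondition}
 \frac{rb'}{b}\le-1+\frac bN\qquad\text{on }[r_0,r_1).
\end{equation}
Its \emph{slope function} is $\psi=|V'|\circ V^{-1}$.
\end{definition}

If $V$ is a $\theta$-profile and $\Lambda\ge1$, then so is
$\Lambda V(\Lambda^\nu r)$. Its slope function is
\[
 \psi_\Lambda(t)=\Lambda^{1+\nu}\psi(t/\Lambda).
\]

\begin{lemma}\label{lem:profiles}
There is a sequence of profiles whose slope functions converge to
$\varphi_1$ pointwise on $(0,1]$, and each of which satisfies
$\psi_\Lambda>\varphi_1$ on $[0,1]$ for all $\Lambda\ge1$.
\end{lemma}
\begin{proof}
\emph{The case $\theta=1$.} Put $a=r|V'|/V$ and $h=a/\beta+b/N-1$, and
let a dot denote $r\,d/dr$. By \eqref{eq:ode} and \eqref{eq:exponents},
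\begin{equation}\label{eq:system}
 \dot a=a\Bigl(a-\beta+\frac bm\Bigr),\qquad
 \dot b=b(N-\alpha a-b),\qquad \dot h=(a-b)h .
\end{equation}
Along each $U_M$ we have $h=0$ and $b<N$. For fixed values of $V$ and
$V'$, the quantity $h$ is strictly increasing in $r$.

Fix $1<t_0<M$. Solve \eqref{eq:ode} for $r\ge r_0$, with $V(r_0)=t_0$
and $V'(r_0)=-\varphi_M(t_0)$, where $r_0$ is slightly larger than
$U_M^{-1}(t_0)$. Then $h>0$ and $b<N$ at $r_0$, and \eqref{eq:system}
preserves both inequalities. Since
$(r^{N-k}|V'|^m)'=N\beta^mr^{N-1}V^\alpha$, the solution continues with
$V'<0$ as long as $V>0$. At a first zero its derivative is finite and
nonzero.

Suppose that $V$ has no zero. Then $a\le\beta$ throughout, for otherwise
$\dot a\ge a(a-\beta)$ would force $a$ to blow up. Moreover,
\[
 \frac{\dot a}{a}=\frac Nm\,h+\frac{kp}{m\beta}(\beta-a),
\]
so $a$ increases to $\beta$. Since $\alpha\beta>N$, it follows that
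$b\to0$, and hence $h\to0$. But $h>0$ and eventually
$\dot h=(a-b)h>0$, a contradiction. Thus $V$ vanishes at some $r_1$.
From $h>0$, $b<N$, and $\alpha\beta=N+q$ we also obtain
\begin{equation}\label{eq:strictb}
 \frac{\dot b}{b}=N-\alpha a-b<-q\Bigl(1-\frac bN\Bigr)<-1+\frac bN .
\end{equation}

\emph{The slope function.} With $t=V$ as the independent variable,
\eqref{eq:ode} reads
\begin{equation}\label{eq:tsystem}
 \frac{dr}{dt}=-\frac1\psi,\qquad
 \frac{d\psi}{dt}
 =\frac{N-k-N\beta^m(\theta r)^kt^\alpha\psi^{-m}}{m\theta r}.
\end{equation}
The last expression is strictly decreasing in $r$. Keep $\theta=1$.
Wherever $\psi(t)=\varphi_M(t)$, the inequality $h>0$ gives
$r>U_M^{-1}(t)$, and therefore $\psi'(t)<\varphi_M'(t)$. Consequently
$\psi\ge\varphi_M$ on $[0,t_0]$. As $\psi(0)>0$, we get
$\psi>\varphi_{t_0}$ on $[0,t_0]$.

\emph{Perturbation.} The right sides of \eqref{eq:tsystem} are
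continuous in $t$ and smooth in $(r,\psi,\theta)$. For $\theta<1$ close
to $1$, the solution with the same initial data therefore exists on
$[0,t_0]$, is uniformly close to the previous one, and still satisfies
$\psi>\varphi_{t_0}$. For this solution
\[
 rb'/b=k-\alpha r\psi/t-(b-N+k)/\theta .
\]
Thus \eqref{eq:bcondition} holds for small $t$ uniformly in $\theta$,
and it holds for the remaining $t$ by \eqref{eq:strictb}. We have
obtained a $\theta$-profile. By scaling,
$\psi_\Lambda>\varphi_{\Lambda t_0}\ge\varphi_1$ on $[0,1]$.

Finally, $\psi\to\varphi_M$ locally uniformly on $(0,t_0]$ as
$r_0\downarrow U_M^{-1}(t_0)$ and $\theta\uparrow1$. A diagonal sequence
with $M\downarrow1$ has the required properties.
\end{proof}

\section{The gradient comparison}\label{sec:gradient}

In this section we prove the sharp gradient bound and deduce
Theorem~A. For $\kappa\in\RR^{n-1}$ we write
$\kappa_i^s=\kappa_i/(1-s\kappa_i)$. These are the principal curvatures
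of the inner parallel hypersurface at distance $s$, and
$d\kappa_i^s/ds=(\kappa_i^s)^2$.

\subsection{Curvature along normal lines}

\begin{lemma}\label{lem:invariance}
Let $V$ be a $\theta$-profile, let $r_0\le r_-<r_+\le r_1$, and let
$d>\theta(r_+-r_-)$. Suppose that $\kappa_i\le1/d$ for all $i$, and that
\[
 (\chi\kappa,\chi')\in\Gb_k,\qquad
 \sigma_k(\chi\kappa,\chi')\ge\cc V^\alpha\qquad\text{at }r=r_+ .
\]
Then there is $s\in(0,d)$ such that
$F(\chi\kappa^s,\chi')>\cc V^\alpha$ at $r=r_-$.
\end{lemma}
\begin{proof}
Choose $\theta'>\theta$ and $s_0>0$ so that $s(r)=s_0+\theta'(r_+-r)$
is less than $d$ on $[r_-,r_+]$. We prove that
\begin{equation}\label{eq:goal}
 F(\chi\kappa^{s(r)},\chi')>\cc V^\alpha\qquad\text{on }[r_-,r_+].
\end{equation}

\emph{The equality set.} Suppose that $V(r)>0$ and
$(\chi\kappa^s,\chi')\in\Gamma_k$. Put $\lambda=\theta r\kappa^s$, so
that $\lambda\in\Gamma_{k-1}$, and put $\mu=H_k/H_{k-1}$. By
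\eqref{eq:ode},
\begin{equation}\label{eq:D}
 \begin{gathered}
 \sigma_k(\chi\kappa^s,\chi')-\cc V^\alpha
 =\frac1k\binom{N-1}{k-1}\Bigl(\frac{\chi}{\theta r}\Bigr)^kH_{k-1}\,\DD,\\
 \DD:=(N-k)(\mu-1)+b\Bigl(1-\frac1{H_{k-1}}\Bigr).
 \end{gathered}
\end{equation}
Where $\DD=0$, we have
\begin{equation}\label{eq:signs}
 \mu\le1\le H_1,\qquad \partial\DD/\partial\lambda_i>0 .
\end{equation}
The second statement follows from $T_{k-1}>0$. For $k=1$ the first is
clear, since $\mu=H_1=1$. For $k\ge2$, the inequality $H_{k-1}<1$ would
give $\mu>1$, contrary to \eqref{eq:maclaurin}. Hence $H_{k-1}\ge1$, and
both inequalities follow.

\emph{The endpoint $r_+$.} Suppose first that $V(r_+)>0$. If the
hypothesis holds with strict inequality, then \eqref{eq:goal} holds at
$r_+$ by monotonicity. If it holds with equality, then $\kappa\ne0$ by
\eqref{eq:signs}, and passing to $\kappa^{s_0}$ strictly increases
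$\sigma_k$.

Suppose next that $V(r_+)=0$. Then $\chi'<0$, so Lemma~\ref{lem:schur}
gives $\kappa\in\Gamma_k$. The hypothesis says that
$Q:=\sigma_k/\sigma_{k-1}$ is at least $-\chi'/\chi$ at $\kappa$. The
identity
\begin{equation}\label{eq:trace}
 \sum_i\lambda_i^2\,\frac{\partial\sigma_j}{\partial\lambda_i}
 =\sigma_1\sigma_j-(j+1)\sigma_{j+1}
\end{equation}
and \eqref{eq:newton} give, wherever $\sigma_{k-1}>0$,
\begin{equation}\label{eq:quotient}
 \sum_i\lambda_i^2\,\frac{\partial Q}{\partial\lambda_i}
 =kQ^2-\frac{(k+1)\sigma_{k+1}}{\sigma_{k-1}}\ge\frac{k}{N-k}\,Q^2 .
\end{equation}
Thus $Q(\kappa^{s_0})>Q(\kappa)$, and \eqref{eq:goal} again holds at
$r_+$.

\emph{Propagation.} If \eqref{eq:goal} fails, let $r_*<r_+$ be the
largest point where it fails. Then $V(r_*)>0$, so \eqref{eq:D} applies
near $r_*$ with $\lambda=\theta r\kappa^{s(r)}$. We have $\DD(r_*)=0$
and $\dot\DD(r_*)\ge0$, where the dot again denotes $r\,d/dr$. Now
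\[
 \dot\lambda_i=(\lambda_i-\lambda_i^2)
 -\Bigl(\frac{\theta'}\theta-1\Bigr)\lambda_i^2 .
\]
By \eqref{eq:signs}, the last term makes a strictly negative
contribution to $\dot\DD(r_*)$.

Let $\partial$ denote differentiation along the vector field
$(\lambda_i-\lambda_i^2)$. At $r_*$ put $\delta=1-\mu\ge0$ and
$\hat b=b/H_{k-1}>0$. Then $\DD=0$ reads $b=\hat b+(N-k)\delta$. From
\eqref{eq:quotient}, \eqref{eq:trace}, and \eqref{eq:signs},
\[
 \partial\mu\le\mu-\mu^2=\mu\delta,\qquad
 \frac{\partial H_{k-1}}{H_{k-1}}=k-1-(N-1)H_1+(N-k)\mu\le-(N-k)\delta .
\]
Together with \eqref{eq:bcondition}, these give
\begin{align*}
 \dot\DD
 &<(N-k)\,\partial\mu+\frac{\dot b}{b}\,(b-\hat b)
   +\hat b\,\frac{\partial H_{k-1}}{H_{k-1}}\\
 &\le(N-k)\,\delta\Bigl[\mu-1+\frac bN-\hat b\Bigr]
  =-(N-k)\,\delta\Bigl[\frac kN\,\delta+\frac{N-1}{N}\,\hat b\Bigr]\le0 .
\end{align*}
This contradiction proves \eqref{eq:goal}.
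\end{proof}

\subsection{The two-point estimate}

\begin{theorem}\label{thm:gradient}
Let $\Omega$ be $\RR^n$ or a ball, and let $0\le u\le1$ be a solution in
$\Omega$. If $\Omega$ is a ball, assume that near $\partial\Omega$ the
function $u$ is $C^1$ up to the boundary and satisfies
$|Du|_*\le\varphi_1(u)$. Then $u$ is Lipschitz and
\[
 |Du|_*\le\varphi_1(u)\qquad\text{almost everywhere in }\Omega .
\]
\end{theorem}
\begin{proof}
Proposition~\ref{prop:continuity} shows that $u$ is Lipschitz. Fix one
of the $\theta$-profiles of Lemma~\ref{lem:profiles}, and set
\[
 \ell(\Lambda)=\operatorname*{ess\,sup}_\Omega
 \frac{|Du|_*}{\psi_\Lambda(u)},\qquad\Lambda\ge1 .
\]
Since $\psi$ is positive and continuous on a compact interval, $\ell$ is
continuous and tends to $0$ at infinity. We shall show that $\ell$ takes
no value in $(1,1/\theta)$. Then $\ell(1)\le1$. The theorem follows by
letting $\psi\to\varphi_1$, since $Du=0$ almost everywhere on $\{u=0\}$.

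Suppose that $1<\ell:=\ell(\Lambda)<1/\theta$. Let $V$ be the profile
with slope function $\psi_\Lambda$, extended slightly beyond $r_1$ as a
$C^2$ function with $V'<0$. The function $\rho=V^{-1}(u)$ is bounded,
and its Lipschitz constant is $\ell$. Therefore
\[
 g=\sup_{x,y}\bigl(\rho(y)-\rho(x)-|y-x|\bigr)>0 .
\]

If $\Omega=\RR^n$, subtract $\eps_j\|x\|^2$ with $\eps_j\downarrow0$,
and let $(x_j,y_j)$ be a maximum point. For large $j$ the maximum is at
least $g/2$, and $\eps_j\|x_j\|\to0$.

If $\Omega$ is a ball, take $\eps_j=0$, and let $(x_j,y_j)$ be one fixed
maximum point in $\overline\Omega\times\overline\Omega$. Near
$\partial\Omega$ the local Lipschitz constant of $\rho$ is less than
$1$, because $\psi_\Lambda>\varphi_1$. Neither point can then lie on
$\partial\Omega$, since moving it toward the other would increase the
function.

In both cases, along a subsequence, $\rho(x_j)\to r_-$,
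$\rho(y_j)\to r_+$, and $y_j-x_j\to de$ with $|e|=1$. Here
\[
 0<g/2\le r_+-r_-\le\ell d,\qquad\text{so}\qquad d>\theta(r_+-r_-).
\]
Apply \eqref{eq:jets}--\eqref{eq:sums} with $\omega(t)=t$. In
coordinates adapted to $e$, both gradients tend to $e_n$, and we may
arrange that $A_j\to d^{-1}I\oplus0$. Since $V$ is decreasing, superjets
of $\rho$ give subjets of $u$. Thus (S1) at $y_j$ shows that
\[
 W\bigl(|V'|\xi_j,\ |V'|Y_j-V''\xi_j\otimes\xi_j\bigr)
\]
belongs to $\Gb_k$ and has $\sigma_k\ge\cc V^\alpha$, with $V$ and its
derivatives evaluated at $\rho(y_j)$. Its trace is nonnegative and
$Y_j\le A_j$, so the $Y_j$ are bounded. We may assume $Y_j\to Y$.

Let $\kappa$ be the eigenvalues of the form $K$ in
Lemma~\ref{lem:matrices}. From $Y\le K\oplus0$ and \eqref{eq:eigen}, the
hypotheses of Lemma~\ref{lem:invariance} hold. On the other hand, (S2)
at $x_j$ and the lower bound for $X_j$ give
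\[
 F(\chi\kappa^s,\chi')\le\cc V^\alpha\quad\text{at }r=r_-,
 \qquad\text{for every }0\le s<d .
\]
This contradicts Lemma~\ref{lem:invariance}.
\end{proof}

\subsection{Rigidity and the subcritical theorem}

\begin{proposition}\label{prop:rigidity}
Under the hypotheses of Theorem~\ref{thm:gradient}, suppose that
$u(x_0)=1$ for some $x_0\in\Omega$. Then $\alpha=\alpha_*$ and
$u=U(|x-x_0|)$ in $\Omega$.
\end{proposition}
\begin{proof}
Take $x_0=0$. For $M>1$, the function $U_M^{-1}(u)$ is locally
$1$-Lipschitz on $\{u>0\}$. Following the segment from $0$ to $x$, we
find $u(x)\ge U_M(U_M^{-1}(1)+|x|)$. Letting $M\downarrow1$ gives
\[
 u(x)\ge U(|x|)\ge1-\gamma|x|^q\qquad\text{in }\Omega .
\]

Suppose that $N>n$. Since $q\gamma=\beta$, there is $A>\gamma$ with
$\binom nk(qA)^m<\cc$. The function $u+A|x|^q$ has a strict minimum at
$0$. On a small ball this contradicts Lemma~\ref{lem:comparison}(ii).
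Hence $N=n$, and $U(|x|)$ is a solution.

Fix $\overline B_R\subset\Omega$, and suppose that $u>U$ on
$\partial B_R$. For small $\eps>0$, the value of $u-(1-\eps)U$ at $0$ is
then less than its minimum on $\partial B_R$. This contradicts
Lemma~\ref{lem:comparison}(ii) with $f=(1-\eps)^m\cc U^\alpha$. Thus
$u=U$ at some point other than the origin.
Lemma~\ref{lem:comparison}(iii), applied on the connected set
$\Omega\setminus\{0\}$, gives $u\equiv U$.
\end{proof}

\begin{corollary}\label{cor:blowup}
Let $u_j$ be solutions in $B_{R_j}$, where $R_j\to\infty$, such that
$u_j(0)=1$ and $u_j\le1+1/j$. Then $\alpha=\alpha_*$, and
$u_j\to U(|x|)$ locally uniformly.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:continuity}(i), every subsequence has a further
subsequence that converges locally uniformly. The limit is an entire
solution with maximum $1$ at the origin, so
Proposition~\ref{prop:rigidity} applies.
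\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $m<\alpha<\alpha_*$. We use the doubling argument of Pol\'a\v cik,
Quittner, and Souplet~\cite{PQS}. If \eqref{eq:universal} fails, then
for each $j$ there are a solution $u$ in a domain $\Omega$ and a point
$x\in\Omega$ with
\[
 u(x)^\nu\dist(x,\partial\Omega)>2j\sum_{i\ge0}(1+1/j)^{-i\nu}.
\]
If $u$ exceeds $(1+1/j)u(x)$ somewhere in the ball of radius
$ju(x)^{-\nu}$ about $x$, move $x$ to such a point and repeat. All these
balls lie in one compact subset of $\Omega$, so the process stops at a
point $x_j$. The functions
$u(x_j)^{-1}u(x_j+u(x_j)^{-\nu}\,\cdot\,)$ on $B_j$ contradict
Corollary~\ref{cor:blowup}. This proves \eqref{eq:universal}. Applying
it on large balls shows that entire solutions vanish.

Now let $0<\alpha\le m$. Lemma~\ref{lem:comparison} remains valid, with
$\cc=1$. Suppose that $u\not\equiv0$ is an entire solution, and put
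$I(R)=\min_{\overline B_R}u$. Part (i) gives $u>0$ and
$I(2R)\ge cI(R)$. Apply part (ii) on the ball of radius $R$ about a
point of $\overline B_R$ where $u=I(R)$, with $V=-Ar^q$ and
$\binom nk(qA)^m=\frac12I(2R)^\alpha$. We obtain
\[
 I(R)\ge AR^q\ge c'\,I(R)^{\alpha/m}R^q .
\]
This is impossible for large $R$, because $I(R)\le u(0)$.
\end{proof}

\section{The critical exponent}\label{sec:critical}

Let $\alpha=\alpha_*$, so that $N=n$. We write $G=|x|^{-\beta}$ for the
fundamental solution. By Appendix~\ref{app:ell},
Lemma~\ref{lem:comparison}(iii) applies to $\Phi=c_1G+c_2$ whenever
$c_1>0$. We first show that a peak of bounded height has a tail of
definite size.

\begin{lemma}\label{lem:tail}
There is $c>0$ with the following property. Let $u$ be an entire
solution, let $u(z)=t>0$, and suppose that $u\le2$ on the ball of radius
$t^{-1/\beta}$ about $z$. Then
\[
 u(x)\ge c\,\bigl(t^{-1/\beta}+|x-z|\bigr)^{-\beta}\qquad(x\in\RR^n).
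\]
\end{lemma}
\begin{proof}Put $c_1=1-2^{-1/\beta}$. The doubling argument gives a point $z'$ with
$|z'-z|\le t^{-1/\beta}$ and $t'=u(z')\in[t,2]$, such that $u\le2t'$ on
the ball of radius $r'=c_1(t')^{-1/\beta}$ about $z'$. On $B_1$, the
function $u(z'+r'\,\cdot\,)/t'$ solves an equation whose right side is
at most $C(t')^{kp(\nu-1/\beta)}$. This is bounded, because
$\nu\beta>1$. By Proposition~\ref{prop:continuity}(i), $u\ge t'/2$ on
$\overline B_{c_2r'}(z')$ for a fixed $c_2>0$.
Lemma~\ref{lem:comparison}(i) then gives
$u(x)\ge c_3((t')^{-1/\beta}+|x-z'|)^{-\beta}$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~B]
If $u$ attains its maximum, Proposition~\ref{prop:rigidity} and scaling
give $u=U_M(|x-x_0|)$. Multiplying by $\cc^{1/(\alpha_*-m)}$ to undo the
normalization \eqref{eq:normalized}, we obtain the stated formula with
$\Lambda=M^\nu$. We therefore assume that $u$ has no maximum, and derive
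a contradiction.

\medskip\noindent\emph{Step 1. The first rescaling.}
We shall choose points $x_j$ and radii $R_j\to\infty$ such that
\[
 u_j(x)=M_j^{-1}u(x_j+M_j^{-\nu}x),\qquad M_j=u(x_j),
\]
satisfies $u_j\le1+1/j$ on $B_{R_j}$. We also require that
\[
 r_j=\inf\Bigl\{r>0:\ r^\beta\max_{\partial B_r}u_j\ge2\Bigr\}
\]
be finite for large $j$, with $R_j/r_j\to\infty$.

If $u$ is bounded, choose $x_j$ with $(1+1/j)u(x_j)\ge\sup u$, and take
$R_j=\infty$. If $r_j$ were infinite, $u$ would tend to zero at infinity
and would have a maximum.

If $u$ is unbounded, start at a point $x$ with $u(x)\ge j$. If $u$
exceeds $(1+1/j)u(x)$ somewhere within distance
$j(1+|x|)u(x)^{-1/(m\beta)}$ of $x$, move to such a point and repeat.
Each move multiplies $1+|x|$ by at most $1+ju(x)^{-1/(m\beta)}$. The
values of $u$ grow geometrically, so the product of these factors
converges. The points therefore stay in a compact set, and the process
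stops at some $x_j$ with $M_j\ge j$. By \eqref{eq:exponents} we may take
\[
 R_j=j(1+|x_j|)M_j^{1/\beta}.
\]
Lemma~\ref{lem:comparison}(i) gives $u\ge c(1+|x|)^{-\beta}$, with $c>0$
depending on $u$. Fix $C$ with $c(C/2)^\beta>2$. On the sphere
$|x|=C(1+|x_j|)M_j^{1/\beta}$ we have $M_j^{-\nu}|x|\le1+|x_j|$ for
large $j$, and hence $|x|^\beta u_j>2$. Thus $R_j/r_j\ge j/C$.

In both cases $u_j\to U$ locally uniformly, by
Corollary~\ref{cor:blowup}. Since $U<G$, it follows that
$r_j\to\infty$.

\medskip\noindent\emph{Step 2. The second rescaling.}
By \eqref{eq:exponents}, the functions $w_j(x)=r_j^\beta u_j(r_jx)$
solve
\[
 \sigma_k(W[w_j])=\cc\,r_j^{-q}\,w_j^\alpha .
\]
They satisfy $w_j\le2G$ for $0<|x|\le1$, with equality at some point of
$\partial B_1$. Suppose that $1\le|z|\le2$ and $w_j(z)\ge1$. For large
$j$ we have $R_j\ge3r_j$, so Lemma~\ref{lem:tail} applies to $u_j$ at
$r_jz$. It gives
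\[
 2\ge w_j(z/|z|)\ge c\,\bigl(w_j(z)^{-1/\beta}+|z|-1\bigr)^{-\beta}.
\]
Thus the $w_j$ are uniformly bounded on a fixed neighborhood of
$\partial B_1$. By Proposition~\ref{prop:continuity}(i), applied to a
fixed multiple of $w_j$, a subsequence converges uniformly on compact
subsets of $\overline B_1\setminus\{0\}$. The limit $w$ is a
supersolution and a subsolution with right side $0$, and $w=2$ at some
point of $\partial B_1$.

We claim that
\begin{equation}\label{eq:pinch}
 G\le w\le G+1\qquad\text{in }B_1\setminus\{0\}.
\end{equation}
Fix $R>0$. Lemma~\ref{lem:comparison}(i) gives
$u_j\ge(R^\beta U(R)-o(1))G$ outside $B_R$. Letting $j\to\infty$ and
then $R\to\infty$ proves the lower bound. For the upper bound, put
\[
 \Psi_j(r)=r_j^{-\beta}+\beta\int_r^\infty
 \bigl(1+2^\alpha n(R^{-q}-s^{-q})\bigr)^{1/m}s^{-\beta-1}\,ds,
 \qquad r\ge R .
\]
Then
\[
 r_j^{-\beta}+G\le\Psi_j\le r_j^{-\beta}+(1+2^\alpha nR^{-q})^{1/m}G .
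\]
For large $j$, therefore, $u_j\le\Psi_j$ on both boundary spheres of the
annulus $R<|x|<r_j$. Inside the annulus, \eqref{eq:radial} gives
\[
 F(W[\Psi_j])=q\,2^\alpha\cc\,|x|^{-n-q}>\cc\,(2G)^\alpha\ge\cc u_j^\alpha .
\]
By (S2), $u_j-\Psi_j$ has no interior maximum, so $u_j\le\Psi_j$ on the
annulus. Rescaling, and letting $j\to\infty$ and then $R\to\infty$,
completes the proof of \eqref{eq:pinch}.

\medskip\noindent\emph{Step 3. The regular part of the limit.}
Put $\phi=w-G\in[0,1]$. Since $\phi=1$ at a boundary point,
Lemma~\ref{lem:comparison}(iii) gives $\phi>0$ in $B_1\setminus\{0\}$.
For $0<\eps<1$, the function $w-(1-\eps)G$ tends to infinity at the
origin. By the same lemma, its minimum over $0<|x|\le\frac12$ is
attained on $\partial B_{1/2}$. Letting $\eps\to0$ shows that
\[
 \phi_0:=\liminf_{x\to0}\phi(x)\ge\min_{\partial B_{1/2}}\phi>0 .
\]

By \eqref{eq:pinch}, the functions $\varrho^\beta w(\varrho\,\cdot\,)$
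tend to $G$ uniformly on $\{\frac14<|x|<4\}$ as $\varrho\to0$.
Proposition~\ref{prop:savin} improves this to convergence in $C^{2,1/2}$
on $\{\frac12<|x|<2\}$. Subtracting the equations for $w$ and $G$, we
see that near the origin $\phi$ solves a linear equation with no
zeroth-order term. On each rescaled annulus its ellipticity constants
and the $C^{1/2}$ norms of its coefficients are bounded independently
of $\varrho$.

The argument of Gilbarg and Serrin~\cite{GiS} now shows that
$\phi\to\phi_0$ at the origin. Indeed, $\phi-\phi_0+\eps$ is a positive
solution near $0$, and it is at most $2\eps$ at a sequence of points
tending to $0$. By the Harnack inequality it is at most $C\eps$ on the
spheres through these points. By the maximum principle the same bound
holds between the spheres. Interior Schauder estimates for
$\phi-\phi_0$ then give $|x|\,|D\phi(x)|_*\to0$. These linear results
can be found in \cite[Chapters 3, 6, and 9]{GT}.

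Consequently, for all small $\varrho$, we have on $\partial B_\varrho$
\begin{equation}\label{eq:neck}
 |Dw|_*\le\beta\varrho^{-\beta-1}+|D\phi|_*
 <\beta\varrho^{-\beta-1}+\frac{(\beta+1)\phi}{\varrho}
 \le\beta\,w^{1+1/\beta}.
\end{equation}
The last inequality is the convexity of $t\mapsto t^{1+1/\beta}$.

\medskip\noindent\emph{Step 4. The gradient bound on a ball.}
Fix $\varrho$ so small that \eqref{eq:neck} holds and
Proposition~\ref{prop:savin} applies to
$\varrho^\beta w_j(\varrho\,\cdot\,)$ for large $j$. The $w_j$ are then
bounded in $C^{2,1/2}$ near $\partial B_\varrho$, and converge to $w$ in
$C^1$ there. The quotient $|Du|_*/u^{1+1/\beta}$ is unchanged by the
second rescaling, and $u_j\to0$ uniformly on $\partial B_{\varrho r_j}$.
Hence \eqref{eq:neck} and \eqref{eq:slope} give, for large $j$,
\begin{equation}\label{eq:final}
 |Du_j|_*<\varphi_1(u_j)\qquad\text{near }\partial B_{\varrho r_j}.
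\end{equation}

Fix such a $j$, and let $M\ge1$ be the maximum of $u_j$ on
$\overline B_{\varrho r_j}$. It is attained in the interior. Since
$\varphi_1\le\varphi_M$, Proposition~\ref{prop:rigidity} applies to
$M^{-1}u_j(M^{-\nu}\,\cdot\,)$ on the corresponding ball. It shows that
$u_j$ is a translate of $U_M(|x|)$ in $B_{\varrho r_j}$. Then
$|Du_j|_*=\varphi_M(u_j)$ throughout this ball, which contradicts
\eqref{eq:final}.
\end{proof}

\appendix
\section{Ellipticity near the fundamental solution}\label{app:ell}

Let $\alpha=\alpha_*$. By \eqref{eq:eigen}, the eigenvalues of $W[G]$
are a positive multiple of
\[
 \Bigl(1,\dots,1,-\frac{n-k}{k}\Bigr).
\]
This vector lies in $\Gamma_{k-1}$ and has $\sigma_k=0$. As computed in
\cite[Appendix~A]{WY}, its Newton tensor $T_{k-1}$ has normal eigenvalue
$\binom{n-1}{k-1}$ and tangential eigenvalue
\[
 \binom{n-2}{k-1}-\frac{n-k}{k}\binom{n-2}{k-2}
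 =\frac1k\binom{n-2}{k-1}>0 .
\]
Thus $T_{k-1}(W[G])>0$, although $W[G]$ lies on the boundary of the
cone.

We use Savin's small perturbation theorem \cite[Theorem~1.1]{Sa}. Let
$\mathcal F(A,\xi,z,x)$ be defined for all symmetric $A$, for
$\|\xi\|,|z|\le\delta$, and for $x$ in the Euclidean unit ball. Suppose
that it is nondecreasing in $A$ and that $\mathcal F(0,0,0,x)=0$.
Suppose also that it is $C^2$ and uniformly elliptic where
$\|A\|\le\delta$. Then every viscosity solution of
$\mathcal F(D^2v,Dv,v,x)=0$ with $|v|\le c$ has $C^{2,1/2}$ norm at most
$\delta$ on the ball of radius $\frac12$. The constant $c>0$ depends
only on $n$, $\delta$, the ellipticity constants, and the $C^2$ bounds
for $\mathcal F$.

\begin{proposition}\label{prop:savin}
For every $\delta>0$ there is $\delta'>0$ with the following property.
Let $0\le\eps\le\delta'$, and let $w$ be a supersolution and a
subsolution with right side $\cc\,\eps\,w^\alpha$ on
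$\{\frac14<|x|<4\}$. If $|w-G|\le\delta'$ there, then the $C^{2,1/2}$
norm of $w-G$ on $\{\frac12<|x|<2\}$ is at most $\delta$.
\end{proposition}
\begin{proof}
For a symmetric matrix $B$ and $z>0$, put
\[
 \mathcal T_\eps(B,z)=\max\bigl\{t:\ B-tI\in\Gb_k,\quad
 \sigma_k(B-tI)\ge\cc\,\eps\,z^\alpha\bigr\}.
\]
This function is nondecreasing in $B$. Conditions (S1) and (S2) for $w$
imply $\mathcal T_\eps\ge0$ and $\mathcal T_\eps\le0$, respectively, on
test functions. For small $\eps$ and for $(B,z)$ near $(W[G],G)$, the
number $\mathcal T_\eps(B,z)$ is the small root $t$ of
$\sigma_k(B-tI)=\cc\eps z^\alpha$. Since $T_{k-1}(W[G])>0$, the implicit
function theorem shows that $\mathcal T_\eps$ is smooth and uniformly
elliptic there, uniformly in $\eps$.

The function $G_\eps=(\eps+|x|^q)^{-\gamma}$ solves the same equation as
$w$, and tends smoothly to $G$ on the annulus as $\eps\to0$. Apply
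Savin's theorem, on finitely many small balls, to $v=w-G_\eps$ and
\[
 \mathcal F(A,\xi,z,x)
 =-\mathcal T_\eps\bigl(W(DG_\eps+\xi,\,-D^2G_\eps-A),\ G_\eps+z\bigr).
 \qedhere
\]
\end{proof}

\end{document}
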